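\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,xcolor}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black,urlcolor=blue!45!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hyp}{\Omega\mathcal M_g(2g-2)^{\mathrm{hyp}}}

\numberwithin{equation}{section}
\title[Teichm\"uller curves and the motion of branch points]
{Algebraically primitive Teichm\"uller curves in \(\hyp\) via the motion of branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

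\begin{document}
\begin{abstract}
We give a short proof that, for all $g\ge3$, every algebraically primitive Teichm\"uller curve in $\hyp$ is generated by the double regular $(2g+1)$-gon or by the regular $4g$-gon. Lee proved this for $g\ge5$ from the arithmetic of the cusps. We instead solve a differential equation on a small disc in the curve, by one argument for all genera.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A translation surface $(X,\omega)$ of genus $g$ generates a Teichm\"uller curve $C$ when its $\GL_2^+(\R)$-orbit is closed. The traces of the elements of the Veech group $\SL(X,\omega)$ then generate a totally real number field $K$, the trace field. One calls $C$ \emph{algebraically primitive} when $[K:\Q]$ takes its largest possible value, $g$. We work in the component $\hyp$, which consists of the pairs $(y^2=f(x),\,dx/y)$ with $f$ squarefree of degree $2g+1$. For $g=2$ it contains infinitely many algebraically primitive curves \cite{Cal,McM03}. Finiteness was proved by Matheus--Wright \cite{MW} in prime genus $g\ge3$, by Bainbridge--Habegger--M\"oller \cite{BHM} with different methods in genus three, and by Eskin--Filip--Wright \cite{EFW} for all $g\ge3$. Lee recently classified these curves for $g\ge5$ \cite{Lee}, after treating the hyperelliptic component with two zeros \cite{Lee2}. We give a simpler proof of the classification, which also covers $g=3,4$.

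\begin{theorem}\label{thm:main}
Let $g\ge3$.
\begin{enumerate}
\item There is an algebraically primitive Teichm\"uller curve in $\hyp$ exactly when $2g+1$ is prime or $g$ is a power of two.
\item The complete list of such curves consists of one curve generated by the double regular $(2g+1)$-gon if $2g+1$ is prime, and one curve generated by the regular $4g$-gon if $g$ is a power of two.
\end{enumerate}
\end{theorem}

Part (1), and part (2) for $g\ge5$, are \cite[Theorem~1.1]{Lee}. Part (2) for $g=3$ was conjectured by Bainbridge--M\"oller \cite{BM}; see also the introduction of \cite{MW}.

Like Lee, we start from the vanishing orders of the eigenforms, which come from the Harder--Narasimhan filtration of the Hodge bundle \cite{YZ,BHM}. Lee passes to a cusp, proves that $K/\Q$ is Galois, and determines the Galois group and the cylinder moduli, with separate arguments for $g=5,6,7$. An Euler characteristic estimate and a list of triangle groups then finish the proof. We need none of these steps. We use two eigenspaces on a small disc in $C$, and compute with $2\times2$ matrices whose entries are linear in $x$.

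Two ingredients have earlier sources. Viewing abelian integrals of the second kind with constant periods as functions of $x$ and of a deformation parameter is standard in Whitham theory and for isoperiodic deformations \cite{FFM,GS,DS}. The Chebyshev families at which we arrive are known: see \cite{TTV} for their real multiplication and \cite{Loc,McM06} for their relation to regular polygons. Picard--Fuchs equations of individual Teichm\"uller curves were studied in \cite{BoM,CK}.

\subsection{Strategy of proof}
\begin{itemize}
\item In Section~\ref{sec:intro}, we recall the eigenspace decomposition along a family $y^2=f(x,t)$ in $C$.
\item In Section~\ref{sec:flat}, we compare the abelian integrals of the last two eigenspaces. This expresses $f$ through two fixed polynomials and a traceless matrix $S$ linear in $x$. The branch points move according to $\dot e^2=-\det S(e,t)$.
\item In Section~\ref{sec:matrix}, we compute $S$ and find that $f=h(x)(T_k(x)-s)$, where $T_k$ is a Chebyshev polynomial and $h$ divides $x^2-1$.
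\item In Section~\ref{sec:polygons}, we let $s\to\infty$ to reach a regular polygon, and deduce Theorem~\ref{thm:main}.
\end{itemize}

\paragraph{\bf AI usage disclosure}
The proof was found and written by an AI system. It relies on no computer calculation.

\subsection{Eigenforms of Teichm\"uller curves}

Let $g\ge3$ and let $C$ be an algebraically primitive Teichm\"uller curve in $\hyp$. We regard $C$ as the orbit of $(X,\omega)$ modulo scalars, a closed analytic curve in $\PP\hyp$. Parametrize a small open piece of $C$ by a holomorphic family over a disc $\Delta$,
\[
 X_t:\ y^2=f(x,t),\qquad \omega=\frac{dx}{y},\qquad t\in\Delta .
\]
The zero of $\omega$ is the point at infinity. We shrink $\Delta$ whenever convenient. A \emph{change of coordinates} means an affine change of $x$ and a rescaling of $y$, both depending holomorphically on $t$, together with a reparametrization of $\Delta$.

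Identify all the spaces $H^1(X_t,\C)$ by the Gauss--Manin connection. The following statement combines M\"oller's decomposition \cite[Proposition~2.4 and Theorem~2.7]{Mol} with \cite[Theorem~1.2]{BHM}, which rests on Yu--Zuo \cite{YZ}.

\begin{proposition}\label{prop:input}
There is a decomposition $H^1(X_t,\C)=H_1\oplus\dots\oplus H_g$ into planes that are independent of $t$, defined over $\R$, and pairwise orthogonal for the cup product, with the following properties.
\begin{itemize}
\item The monodromy on $H_j$ is a Galois conjugate of the standard representation of a finite index subgroup of $\SL(X,\omega)$.
\item The holomorphic forms in $H_j$ form a line $\C\omega_j(t)$, and $\omega_j(t)$ vanishes to order exactly $2g-2j$ at infinity.
\end{itemize}
\end{proposition}

Degrees always refer to the variable $x$ unless we say otherwise. The degree of a vector or matrix is the largest degree of an entry, and \emph{linear} means of degree at most one. Subscripts $x,t$ denote partial derivatives. We use a prime for functions of $x$ alone and a dot for functions of $t$ alone. For column vectors put $v\wedge w=v_1w_2-v_2w_1$. We will use two elementary facts. First,
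\begin{equation}\label{eq:traceless}
 v\wedge Zw=w\wedge Zv\qquad\text{if }\tr Z=0 .
\end{equation}
Second, if $v,w$ are polynomial vectors, the entries of $v$ are coprime, and $v\wedge w=0$, then
\begin{equation}\label{eq:divide}
 w=\nu v\qquad\text{for a polynomial $\nu$ with }\deg\nu\le\deg w-\deg v .
\end{equation}

\section{Consequences of the vanishing orders and flatness}\label{sec:flat}

\subsection{Abelian integrals with constant periods}

Each class in $H^1(X_t,\C)$ has a unique representative $R(x)\,dx/y$ with $\deg R\le2g-1$. We call $R$ its \emph{numerator}; it depends holomorphically on $t$. This form has order $2g-2-2\deg R$ at infinity. In particular, the numerator of $\omega_j$ has degree $j-1$.

\begin{lemma}\label{lem:degree}
The numerator of a non-holomorphic class in $H_j$ has degree $2g-j$.
\end{lemma}

\begin{proof}
Write the degree as $2g-i$ with $1\le i\le g$. The form then has a pole of order $2g-2i+2$ at infinity, where a local primitive of $\omega_i$ has a zero of order $2g-2i+1$. Their product has a nonzero residue. By the bilinear relations, the cup product of the class with $\omega_i$ is nonzero. Hence $i=j$.
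\end{proof}

Fix bases of $H_g$ and $H_{g-1}$, and let $N$ and $\widetilde N$ be the column vectors of their numerators. They have degrees $g$ and $g+1$. Integrating along $X_t$ from a finite Weierstrass point, we obtain
\[
 \phi=\begin{pmatrix}\phi_1\\ \phi_2\end{pmatrix}=\int N\,\frac{dx}{y},
 \qquad
 \psi=\begin{pmatrix}\psi_1\\ \psi_2\end{pmatrix}=\int\widetilde N\,\frac{dx}{y}.
\]
These are multivalued holomorphic functions on the smooth surface $\mathcal X=\{y^2=f(x,t)\}\subset\C^2\times\Delta$. Their periods do not depend on $t$. Therefore $d\phi$ and $d\psi$ are single-valued holomorphic $1$-forms on $\mathcal X$, and they are odd under $y\mapsto-y$. Write $\{\chi_1,\chi_2\}$ for the Jacobian defined by $d\chi_1\wedge d\chi_2=\{\chi_1,\chi_2\}\,dx\wedge dt$.

\begin{lemma}\label{lem:jacobians}
After shrinking $\Delta$, the Jacobians $\{\phi_1,\phi_2\}$ and $\{\psi_1,\psi_2\}$ are polynomials in $x$ of degrees exactly $0$ and $2$ for every $t$. Each $\{\psi_i,\phi_j\}$ is linear.
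\end{lemma}

\begin{proof}
The wedge product of two odd forms is even. Near $y=0$, an even holomorphic $2$-form can be written as $F(y^2,t)\,y\,dy\wedge dt=\frac12F(f,t)f_x\,dx\wedge dt$. So all these Jacobians are holomorphic functions on $\C\times\Delta$.

Since $d\phi$ and $d\psi$ are odd, up to additive constants independent of $t$ we have convergent expansions in odd powers of $x^{1/2}$ at infinity,
\[
 \phi=a(t)x^{1/2}+O(x^{-1/2}),\qquad \psi=b(t)x^{3/2}+O(x^{1/2}),
\]
with nonzero vectors $a(t),b(t)$. Consequently the Jacobians are polynomials, and
\[
 \{\phi_1,\phi_2\}=\tfrac12\,a\wedge\dot a,\qquad
 \{\psi_i,\phi_j\}=O(x),\qquad
 \{\psi_1,\psi_2\}=\tfrac32(b\wedge\dot b)\,x^2+O(x).
\]

By Lemma~\ref{lem:degree}, the entries of $a(t)$ are the coefficients of a linear form on $H_g$ with kernel $\C\omega_g(t)$. If $a\wedge\dot a\equiv0$, this line is constant on $\Delta$, hence on the whole Teichm\"uller disc, and so it is invariant under the monodromy. The Veech group contains a nontrivial unipotent element \cite{Vee89}. A power of it acts on $H_g$ as a nontrivial real unipotent, whose only eigenline is real. A line of holomorphic forms is never real, so $a\wedge\dot a\not\equiv0$. The same argument for $H_{g-1}$ gives $b\wedge\dot b\not\equiv0$.
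\end{proof}

\begin{proposition}\label{prop:L}
After a change of coordinates, there is a traceless linear matrix $L(x,t)$ such that
\[
 \phi_t=L\phi_x,\qquad \phi_x\wedge\phi_t=1 .
\]
\end{proposition}

\begin{proof}
Write $d\psi=M\,d\phi$. By Cramer's rule, the entries of $M$ are $\pm\{\psi_i,\phi_j\}/\{\phi_1,\phi_2\}$, and its determinant is $\{\psi_1,\psi_2\}/\{\phi_1,\phi_2\}$. By Lemma~\ref{lem:jacobians}, $M$ is linear and $\det M$ has degree exactly two. Thus $M_x$ is an invertible matrix depending only on $t$. Comparing the mixed derivatives of $\psi_x=M\phi_x$ and $\psi_t=M\phi_t$ gives $M_t\phi_x=M_x\phi_t$. Hence $\phi_t=L\phi_x$ with the linear matrix $L=M_x^{-1}M_t$.

Since $\tr L$ is linear, the flow of the equation $dx/dt=-\frac12\tr L(x,t)$ has the form $x=\rho(t)\tilde x+\sigma(t)$. Taking $\tilde x$ as the new coordinate replaces $L$ by $\rho^{-1}\bigl(L-\frac12(\tr L)I\bigr)$, which is traceless. The Jacobian $\phi_x\wedge\phi_t$ remains a nowhere vanishing function of $t$, and we make it $1$ by reparametrizing $\Delta$.
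\end{proof}

\subsection{The motion of the branch points}

The trace condition has a strong consequence: the span of the numerators of $H_g$ does not depend on $t$.

\begin{proposition}\label{prop:system}
After rescaling $y$, there are coprime polynomials $A,B\in\C[x]$ of degrees $g$ and $g-1$, independent of $t$, and a traceless linear matrix $S(x,t)$ with the following properties. Put $P=(A,B)^{\mathsf T}$ and $q=\det S$. Then
\begin{align}
 f&=P\wedge SP,\label{eq:f}\\
 f_t&=2q\,P\wedge P'+SP\wedge S_xP,\label{eq:ft}
\end{align}
and every root $e(t)$ of $f$ satisfies
\begin{equation}\label{eq:roots}
 \dot e^{\,2}=-q(e,t).
\end{equation}
\end{proposition}

\begin{proof}
Let $u=\phi_x=N/y$. Proposition~\ref{prop:L} gives $u_t=(Lu)_x$ and $u\wedge Lu=1$. The second equation says that $f=N\wedge LN$. As $f$ is squarefree, the entries of $N$ are coprime. Differentiating $u\wedge Lu=1$ in $x$ and using \eqref{eq:traceless}, we get
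\[
 0=u\wedge Lu_x+u\wedge(Lu)_x=u\wedge(2u_t-L_xu).
\]
Hence $N\wedge(N_t-\frac12L_xN)=0$, and \eqref{eq:divide} gives $N_t-\frac12L_xN=\nu(t)N$. Multiplying both $y$ and $N$ by $\exp(-\int\nu\,dt)$, we may assume that $\nu=0$.

Let $G(t)\in\SL_2(\C)$ solve $\dot G=\frac12L_xG$. Then $P=G^{-1}N$ is independent of $t$. Its entries span the numerators of $H_g$, so we can choose the initial value of $G$ to give them degrees $g$ and $g-1$. With $S=G^{-1}LG$ we have \eqref{eq:f}.

For $v=G^{-1}u=P/y$, the equation $u_t=(Lu)_x$ becomes $v_t=Sv_x+\frac12S_xv$. Multiplying by $2y^3$ gives
\[
 f_x\,SP-f_t\,P=f\,(2SP'+S_xP).
\]
Taking the wedge product with $SP$ and dividing by $f$ yields \eqref{eq:ft}. At a root $e$ of $f$ we have $f_t=-\dot ef_x$ and $f_x\ne0$, so the same identity gives $SP=-\dot eP$ there. Since $P(e)\ne0$, the number $-\dot e$ is an eigenvalue of the traceless matrix $S(e,t)$. This is \eqref{eq:roots}.
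\end{proof}

\section{\texorpdfstring{The matrix $S$}{The matrix S}}\label{sec:matrix}

Let $T_k$ be the Chebyshev polynomial with $T_k(\cos\theta)=\cos k\theta$. In this section we solve \eqref{eq:f}--\eqref{eq:roots} and obtain the following.

\begin{theorem}\label{thm:chebyshev}
After a change of coordinates, with $s$ as the parameter on $\Delta$, the family is
\[
 y^2=h(x)\bigl(T_k(x)-s\bigr),
\]
where $h$ is a monic divisor of $x^2-1$ and $k=2g+1-\deg h$.
\end{theorem}

\subsection{\texorpdfstring{Computation of $\det S$}{Computation of det S}}

We have $f_t=P\wedge S_tP$ by \eqref{eq:f}, and $SP\wedge S_xP=-P\wedge SS_xP$ by \eqref{eq:traceless}. So \eqref{eq:ft} reads $P\wedge\bigl(2qP'-(S_t+SS_x)P\bigr)=0$. By \eqref{eq:divide}, there is a linear polynomial $\nu(x,t)$ with
\begin{equation}\label{eq:ode}
 2qP'=(S_t+SS_x+\nu I)P .
\end{equation}
The matrix on the right is linear. Hence, for each $t$, the polynomial $q(\cdot,t)$ lies in the fixed vector space
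\[
 \mathcal V=\{r\in\C[x]:\ \deg r\le2,\ \ rP'=EP\text{ for some linear matrix }E\}.
\]
Here $E$ is determined by $r$, because $A$ and $B$ are coprime and $\deg A\ge2$.

\begin{lemma}\label{lem:V}
\leavevmode
\begin{enumerate}
\item If $r\in\mathcal V$ is nonzero, then its matrix $E$ is not constant.
\item $\dim\mathcal V\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $rP'=EP$ as
\[
 rA'=E_{11}A+E_{12}B,\qquad rB'=E_{21}A+E_{22}B .
\]
Comparing degrees in the second equation shows that $E_{21}$ is always constant.

(1) Suppose that $E$ is constant. Comparing degrees gives $\deg r\le1$ and $E_{21}=0$. Then $rB'=E_{22}B$, so $r$ has degree one and its root $x_0$ is a root of $B$. The first equation gives $E_{11}\ne0$ by degrees, and $E_{11}A(x_0)=0$ by evaluation. This contradicts the coprimality of $A$ and $B$.

(2) No $r\in\mathcal V$ of degree two divides $B$. Indeed, such an $r$ would divide $E_{11}A$, forcing $E_{11}=0$, whereas $rA'$ has larger degree than $E_{12}B$.

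Suppose that $\dim\mathcal V\ge2$, and let $x_0$ be a root of $B$. If $r\in\mathcal V$ satisfies $r(x_0)B'(x_0)=0$, then the second equation gives $E_{21}=0$. Thus $rB'=E_{22}B$, and $r$ vanishes at every root of $B$.

If $B$ has two distinct roots, choose a nonzero $r\in\mathcal V$ with $r(x_0)=0$. It vanishes at both roots, so it has degree two and divides $B$. If $x_0$ is the only root of $B$, then $B'(x_0)=0$ because $g\ge3$. So every element of $\mathcal V$ vanishes at $x_0$. By dimension, $\mathcal V$ contains $(x-x_0)^2$, which divides $B$. Both cases are impossible.
\end{proof}

Part (2) is the first place where $g\ge3$ is needed; for $g=2$ the space $\mathcal V$ has dimension three.

Since the family is not constant, \eqref{eq:roots} shows that $q\not\equiv0$. After shrinking $\Delta$, Lemma~\ref{lem:V} therefore gives
\[
 q(x,t)=\lambda(t)\,q_0(x),\qquad \lambda(t)\ne0,\quad q_0\ne0 .
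\]
From now on let $E$ be the linear matrix, independent of $t$, with $2q_0P'=EP$. By \eqref{eq:ode} and uniqueness,
\begin{equation}\label{eq:S}
 S_t+SS_x+\nu I=\lambda E .
\end{equation}
We call a root of $f$ \emph{stationary} if it does not depend on $t$. By \eqref{eq:roots}, every stationary root is a root of $q_0$.

\subsection{\texorpdfstring{Computation of $S$}{Computation of S}}

Factor $q_0=l_1l_2$ into two linear polynomials, which may be constant. Let $l$ be one of them. For a linear polynomial, vector or matrix $Z$, let $\overline Z$ be its value at the root of $l$, or its coefficient of $x$ if $l$ is constant. In either case, $\overline Z=0$ exactly when $Z/l$ is independent of $x$.

\begin{lemma}\label{lem:kernel}
After shrinking $\Delta$, the kernel of $\overline S(t)$ is a line independent of $t$.
\end{lemma}

\begin{proof}
We have $\overline E\ne0$, since otherwise $(q_0/l)P'=(E/2l)P$ would contradict Lemma~\ref{lem:V}(1). Also $\overline E$ is singular. To see this, evaluate $2q_0P'=EP$ at the root of $l$, or take the coefficient of $x^{g+1}$ if $l$ is constant. Thus $\overline E$ is not scalar, and it has at most two eigenlines.

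The matrix $\overline S$ is traceless with determinant zero, so $\overline S^{\,2}=0$. Equation~\eqref{eq:S} gives
\[
 \overline S_t+\overline S\,S_x+\overline\nu I=\lambda\overline E .
\]
As $\overline E$ is not scalar, $\overline S\not\equiv0$. After shrinking $\Delta$, the kernel of $\overline S$ is a line $W(t)$, equal to its image. This line is preserved by $\overline S\,S_x$. It is also preserved by $\overline S_t$, because $\overline S\,\overline S_t+\overline S_t\,\overline S=0$. Hence $W(t)$ is an eigenline of $\overline E$, and by continuity it is constant.
\end{proof}

\begin{proposition}\label{prop:shape}
The polynomials $l_1,l_2$ are not proportional. In a suitable constant basis of $\C^2$ of determinant one,
\[
 S=\begin{pmatrix}0&-\beta(t)\,l_2\\ \alpha(t)\,l_1&0\end{pmatrix},\qquad \alpha\beta=\lambda .
\]
\end{proposition}

\begin{proof}
Let $w_i$ span the kernel given by Lemma~\ref{lem:kernel} for $l=l_i$. Then $Sw_i/l_i$ is independent of $x$. In a basis of determinant one beginning with $w_1$, we have
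\[
 S=\begin{pmatrix}\gamma l_1&m\\ \alpha l_1&-\gamma l_1\end{pmatrix},
 \qquad \lambda l_2=-\gamma^2l_1-\alpha m .
\]
Here $\alpha,\gamma$ are functions of $t$, and the linear polynomial $m$ is not proportional to $l_1$ because $\overline S\ne0$.

If $l_2$ is proportional to $l_1$, it follows that $\alpha=0$. Then $f=P\wedge SP$ is divisible by the second coordinate of $P$ in this basis, a fixed polynomial of degree at least $g-1\ge2$. So $f$ has two distinct stationary roots. This is impossible, since $q_0$ is a multiple of $l_1^2$ and has at most one root.

Thus $l_1,l_2$ are not proportional. If $w_1,w_2$ were dependent, we would get $Sw_1=0$ and $q=0$. So we may take $(w_1,w_2)$ as the basis, scaled to have determinant one. The columns of $S$ are then $l_1$ and $l_2$ times vectors independent of $x$. The condition $\tr S=0$ forces the diagonal to vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chebyshev}]
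Let $U,V$ be the coordinates of $P$ in the basis of Proposition~\ref{prop:shape}. Equations \eqref{eq:f} and \eqref{eq:ft} become
\[
 f=\alpha\,l_1U^2+\beta\,l_2V^2,\qquad f_t=\lambda h,
\]
where
\[
 h=2q_0\,(UV'-U'V)+(l_1l_2'-l_1'l_2)\,UV
\]
does not depend on $t$. Choose a coordinate $s$ on $\Delta$ with $\dot s=\lambda$. Then $f=f_0(x)+s\,h(x)$, and $h\ne0$ because the family is not constant. Since $f$ is squarefree, $l_1U^2$ and $l_2V^2$ are linearly independent. Hence $\alpha$ and $\beta$ are affine functions of $s$, and $\lambda=p(s)$ for a polynomial $p$ of degree at most two in $s$.

Put $T=-f_0/h$. At most two roots of $f$ are stationary; let $e(t)$ be another root. Then $T(e)=s$, so $T'(e)\dot e=\lambda$. Together with $\dot e^{\,2}=-\lambda q_0(e)$, this gives $q_0(e)T'(e)^2=-p(T(e))$. As $e$ is not constant,
\begin{equation}\label{eq:T}
 q_0\,(T')^2=-p(T)
\end{equation}
holds identically in $x$.

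The polynomial $q_0$ is squarefree by Proposition~\ref{prop:shape}. So a finite pole of $T$ of order $n$ would be a pole of order at least $2n+1$ on the left of \eqref{eq:T}, and at most $2n$ on the right. Thus $T$ is a polynomial and $f=h\cdot(s-T)$. The roots of $h$ are simple and stationary, so $h$ divides $q_0$. In particular $k=\deg T=2g+1-\deg h\ge5$.

Comparing degrees in \eqref{eq:T} gives $\deg q_0+2k-2=k\deg p$, whence $\deg q_0=\deg p=2$. The roots of $p$ are distinct because $q_0$ is not a square. Make affine changes of $x$ and of $s$ (and so of $T$) that move the roots of $q_0$ and $p$ to $\pm1$. Comparing leading coefficients, \eqref{eq:T} becomes
\[
 (1-x^2)(T')^2=k^2(1-T^2).
\]
Differentiation gives Chebyshev's equation $(1-x^2)T''-xT'+k^2T=0$, whose polynomial solutions are the multiples of $T_k$. Since $T(1)^2=1$, we have $T=\pm T_k$. It remains to absorb the sign into $s$ and a constant into $y$.
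\end{proof}

\section{Regular polygons}\label{sec:polygons}

We recall Veech's examples \cite{Vee89,Vee92}. Up to scaling, the double regular $(2g+1)$-gon and the regular $4g$-gon are the surfaces
\begin{equation}\label{eq:polygons}
 \Bigl(y^2=x^{2g+1}-1,\ \frac{dx}{y}\Bigr)\qquad\text{and}\qquad
 \Bigl(y^2=x(x^{2g}-1),\ \frac{dx}{y}\Bigr).
\end{equation}
Each generates a Teichm\"uller curve in $\hyp$. Its trace field is $\Q(\cos(2\pi/n))$, where $n=2g+1$ and $n=4g$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be algebraically primitive, and take $h$ and $k$ from Theorem~\ref{thm:chebyshev}.

Suppose that $h=x^2-1$. Put $\xi=T_k(x)$ and $\eta=yT_k'(x)/k$. Since $(x^2-1)(T_k')^2=k^2(T_k^2-1)$, we have
\[
 \eta^2=(\xi^2-1)(\xi-s),\qquad \frac{d\xi}{\eta}=k\,\frac{dx}{y}.
\]
So $\omega$ is pulled back from an elliptic curve. Its periods form a lattice preserved by the Veech group, which gives $K=\Q$, a contradiction. Hence $\deg h\le1$.

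The surfaces $(y^2=h(x)(T_k(x)-s),\,dx/y)$ define a holomorphic map from $\C\setminus\{\pm1\}$ to $\PP\hyp$. It sends a disc into the closed analytic subset $C$, so its whole image lies in $C$. Put $s=2^{k-1}\rho^k$ and replace $x$ by $\rho x$. As $\rho\to\infty$,
\[
 \frac{h(\rho x)\bigl(T_k(\rho x)-s\bigr)}{\rho^{\deg h}\,s}\longrightarrow x^{\deg h}(x^k-1).
\]
The limit is $x^{2g+1}-1$ or $x(x^{2g}-1)$, and both are squarefree. Since $C$ is closed, it contains one of the surfaces \eqref{eq:polygons}. As $C$ is a single orbit, it is the curve generated by that surface.

Finally, the curve of a polygon in \eqref{eq:polygons} is algebraically primitive exactly when $\varphi(n)/2=g$, where $\varphi$ is Euler's function. For $n=2g+1$ this says that $n$ is prime. For $n=4g$ it says that $g$ is a power of two. This proves (2), and (1) follows.
\end{proof}

\end{document}
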